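\documentclass[10pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage{a4wide}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\F}{\mathbb F}
\newcommand{\Qb}{\overline{\Q}}
\newcommand{\Fb}{\overline{\F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\CCC}{\mathcal C}
\newcommand{\EEE}{\mathcal E}
\newcommand{\HHH}{\mathcal H}
\newcommand{\OOO}{\mathcal O}
\newcommand{\PPP}{\mathcal P}
\newcommand{\SSS}{\mathcal S}
\newcommand{\XXX}{\mathcal X}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}

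\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}

\begin{document}
\title{Connectedness of Hecke algebras in large weight}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{11F33, 11F55, 11F75}
\begin{abstract}
We prove that on a reductive group which is compact at infinity and satisfies weak approximation, any two Hecke eigenforms of the same level and the same large weight are joined by a chain of congruences. For semisimple groups we bound the number of classes which remain if only two arbitrarily large primes may be used. For $\SL_2(\Z)$ a single class remains up to twist, which is a weak form of Maeda's conjecture.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
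A theorem of Mazur says that the Hecke algebra acting on cusp forms of weight $2$ and prime level has connected spectrum \cite[Chapter II, Proposition 10.6]{Ma77}. The reason is that a Jacobian is not a product of principally polarised abelian varieties.
Dieulefait and Pacetti \cite{DP15} carried this argument over to Hilbert modular forms of parallel weight $2$. They deduced that Hilbert newforms of other weights can be joined by chains of congruences, along which the weight and the level are allowed to change. Such chains are of interest because modularity lifting theorems transport cases of functoriality along them, provided that the congruences are of a suitable kind.

Two problems lie outside the range of this argument. The first is whether connectedness holds in a fixed weight and level for groups of higher rank, where no Jacobian is available. The second is to control the primes in the chain, and in particular to avoid the small ones. An extreme form of the second problem is Maeda's conjecture \cite{HM97}, which predicts that the Hecke algebra of $S_k(\SL_2(\Z))$ stays connected when \emph{all} primes are inverted; see \cite{GM12} for numerical evidence.

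In this paper we solve the first problem in large weight for groups which are compact at infinity. As to the second, we show that two primes, which can be taken as large as one likes, leave only a bounded number of components, and in several cases only one. We know of no earlier result of either kind. Both proofs rest on a Weyl law for the forms with prescribed Hecke eigenvalues modulo $p$, and on a comparison of the denominators of its leading constant for different $p$. For $\GL_2$ and a single prime such dimension formulas go back to Jochnowitz \cite{Jo82}, cf.\ also \cite{Ro14,BP19}.

\subsection*{Setup}
Let $G$ be a connected reductive group over $\Q$ which is not a torus, and let $Z$ be its centre. Let $\Phi=\bigsqcup_j\Phi_j$ be the decomposition of the root system of $G_{\Qb}$ into irreducible components, and $\rho$ the half-sum of the positive roots. For a dominant weight $\lambda$ let $V_\lambda$ be the irreducible representation of $G_{\Qb}$ of highest weight $\lambda$. We measure the size of $\lambda$ by
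\[
 |\lambda|=\min_j\,\max_{\alpha\in\Phi_j}\,\langle\lambda+\rho,\alpha^\vee\rangle .
\]
If $G$ is absolutely almost simple, the condition $|\lambda|\geq c$ excludes only finitely many weights.

Let $K\subseteq G(\A_f)$ be a compact open subgroup. If $G(\R)$ is compact, we consider the space of algebraic modular forms (cf.\ \cite{Gr99})
\[
 M_\lambda(K)=\{f:G(\A_f)/K\longrightarrow V_\lambda\mid f(\gamma x)=\gamma f(x)\text{ for all }\gamma\in G(\Q)\}.
\]
We also consider semisimple groups for which $G(\R)$ is non-compact and has discrete series. In that case we always assume that $\lambda$ is regular, and we let $M_\lambda(K)$ be the interior cohomology in the middle degree, with coefficients in $V_\lambda$, of the locally symmetric space of level $K$.

Let $S$ be a finite set of primes such that $K=K_S\prod_{\ell\notin S}K_\ell$ with $K_\ell$ hyperspecial. Let $\HHH^S$ be the commutative ring spanned over $\Z$ by the double cosets $KgK$, $g\in G(\A_f^S)$, and write $\HHH^{S,p}=\HHH^{S\cup\{p\}}$. We denote by $\EEE_\lambda(K)$ the set of systems of eigenvalues $\theta:\HHH^S\longrightarrow\Qb$ which occur in $M_\lambda(K)$.

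Let $v$ be a place of $\Qb$ above the prime $p$. We call $\theta,\theta'\in\EEE_\lambda(K)$ \emph{congruent modulo $v$} if their restrictions to $\HHH^{S,p}$, which are $v$-integral, have the same reduction. For a set of primes $\PPP$, a \emph{$\PPP$-class} is a class for the equivalence relation on $\EEE_\lambda(K)$ generated by the congruences modulo places above $\PPP$. If $\PPP$ is the set of all primes we speak of \emph{classes}.

\subsection*{Results}
Our first theorem is the analogue of Mazur's theorem in arbitrary rank.

\begin{theorem}\label{thm:main}
Suppose that $G(\R)$ is compact and that $G$ satisfies weak approximation. For every $K$ there is a constant $c$ such that for $|\lambda|\geq c$ any two elements of $\EEE_\lambda(K)$ lie in the same class.

If in addition the torsion subgroup of $Z(\Q)$ acts trivially on $V_\lambda$, the conclusion holds with the same constant $c$ for every open subgroup of $K$.
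\end{theorem}

Now let $G$ be semisimple. We call a prime $p\notin S$ \emph{good} if it divides neither $|Z(\Qb)|$ nor the order of a finite subgroup of $G(\Q)$. All large primes are good. For good $p$ let $G(\F_p)$ be the reductive quotient of $K_p$, and let $\nu_p$ be the prime-to-$p$ part of $|G(\F_p)|/|Z(\F_p)|$. Put
\[
 D(\PPP)=\gcd_{p\in\PPP}\nu_p,\qquad
 m(K)=|Z(\Q)\cap K|\sum_{x\in G(\Q)\backslash G(\A_f)/K}|\chi(\Gamma_x)|,
\]
where $\Gamma_x=G(\Q)\cap xKx^{-1}$ and $\chi$ is the virtual Euler characteristic. If $G(\R)$ is compact, then $\chi(\Gamma_x)=|\Gamma_x|^{-1}$.

\begin{theorem}\label{thm:few}
Let $G$ be semisimple and let $\PPP$ be a finite non-empty set of good primes. There is a constant $c$, depending on $K$ and $\PPP$, such that the following holds for $|\lambda|\geq c$.
\begin{enumerate}[label=(\roman*)]
\item If $G(\R)$ is compact, there are at most $D(\PPP)m(K)$ different $\PPP$-classes.
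\item If $G(\R)$ has discrete series and $\lambda$ is regular, there is a union of at most $D(\PPP)m(K)$ different $\PPP$-classes whose generalised eigenspaces span a subspace of codimension at most $c|\lambda|^{-1}\dim M_\lambda(K)$ in $M_\lambda(K)$.
\end{enumerate}
\end{theorem}

The point is that $D(\PPP)$ need not grow with the primes in $\PPP$.

\begin{cor}\label{cor:two}
For every good prime $p$ there are infinitely many good primes $p'$ such that $\PPP=\{p,p'\}$ has the following properties.
\begin{enumerate}[label=(\roman*)]
\item $D(\PPP)$ is bounded by a constant depending only on $G$.
\item Suppose that $G$ is the form of $G_2$, $\Spin_7$, $\Spin_8$, or $\Spin_9$ which is compact over $\R$ and split over every $\Q_\ell$, and that $K$ is hyperspecial everywhere. Then for all but finitely many $\lambda$ any two elements of $\EEE_\lambda(K)$ lie in the same $\PPP$-class.
\end{enumerate}
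\end{cor}

\begin{rem}
\begin{enumerate}[label=(\roman*)]
\item Weak approximation holds for simply connected groups, adjoint groups, and the unitary and special orthogonal groups over any number field, cf.\ \cite[Chapter 7]{PR94}. Totally real base fields are included by restriction of scalars.
\item For each $\ell\notin S$ multiply the double cosets at $\ell$ by powers of $\ell$ so that their eigenvalues are divisible by $\ell$. Then the classes are the connected components of the spectrum of the $\overline{\Z}$-algebra which these operators generate on $M_\lambda(K)$.
\item In general one cannot have a single class in Theorem \ref{thm:few}. For instance, for newforms of prime level $\ell$ and trivial character, local-global compatibility shows that a congruence above $p\nmid2\ell(\ell+1)$ preserves the Atkin--Lehner sign.
\item For $G=\Sp_{2g}$ with $g\leq5$ and $K=\Sp_{2g}(\widehat\Z)$, the proof of Corollary \ref{cor:two} gives $D(\PPP)m(K)\leq2^g$.
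\end{enumerate}
\end{rem}

\subsection*{Hilbert modular forms}
Let $F$ be a totally real field of even degree, and let $G$ be the restriction of scalars of the projective unit group of the totally definite quaternion algebra over $F$ which is unramified at all finite places. By the Jacquet--Langlands correspondence, the second part of Theorem \ref{thm:main} specialises as follows.

\begin{cor}
There is a constant $c(F)$ with the following property. Let $\mathfrak n$ be any level and $(k_\tau)_\tau$ any weight with all $k_\tau\geq c(F)$ even. Then any two cuspidal Hilbert eigenforms of weight $(k_\tau)_\tau$, level $\Gamma_0(\mathfrak n)$, and trivial character are joined by a chain of congruences between such forms.
\end{cor}

\subsection*{The modular group}
For $\SL_2(\Z)$ we obtain a sharper and explicit result. Normalised eigenforms $f,g\in S_k(\SL_2(\Z))$ are congruent modulo $v\mid p$ if $a_\ell(f)\equiv a_\ell(g)$ modulo $v$ for all primes $\ell\neq p$. They are \emph{congruent up to twist} if either this holds, or $a_\ell(f)\equiv\big(\frac{\ell}{p}\big)a_\ell(g)$ modulo $v$ for all primes $\ell\neq p$.

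\begin{theorem}\label{thm:sl2}
Let $\PPP$ be a finite set of primes $p\geq5$ with $\gcd_{p\in\PPP}(p^2-1)=24$, and let $k\geq(\max\PPP)^6$ be even.
\begin{enumerate}[label=(\roman*)]
\item Any two normalised eigenforms in $S_k(\SL_2(\Z))$ are joined by a chain of such forms in which neighbours are congruent up to twist modulo a place above $\PPP$.
\item Without twists there are at most two $\PPP$-classes. If there are two, the number of forms in each differs from $k/24$ by at most $1+(\min\PPP)^2/12$.
\end{enumerate}
\end{theorem}

\begin{cor}\label{cor:sl2}
For every prime $p\geq5$ there are infinitely many primes $p'$ such that Theorem \ref{thm:sl2} applies to $\PPP=\{p,p'\}$. For all large $k$ it also applies to the set of primes in $(\frac12k^{1/6},k^{1/6}]$.
\end{cor}

\begin{rem}
Let $R\subseteq\Q$ be obtained from $\Z$ by inverting all primes except $p$ and $p'$. Theorem \ref{thm:sl2} implies that for large $k$ the $R$-algebra generated on $S_k(\SL_2(\Z))$ by the $T_\ell^2$, $\ell\neq p,p'$, has connected spectrum. The algebra generated by the $T_\ell$ has at most two components. Maeda's conjecture predicts connectedness of both algebras with $\Q$ in place of $R$. Our method neither proves this nor excludes the case of two classes in (ii).
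\end{rem}

\subsection*{Outline of the proofs}
The normalised character of $V_\lambda$ tends to zero at every non-central element of a compact form of $G$ as $|\lambda|\to\infty$. Hence the reduction of $V_\lambda$ modulo $p$ is asymptotically a multiple of the regular representation of $G(\F_p)$, apart from the central character. It follows that the forms whose eigenvalues modulo $p$ lie in a prescribed set span a space of dimension about $r\dim V_\lambda$ with $r\in\nu_p^{-1}\Z$. A $\PPP$-class is such a set for every $p\in\PPP$ at once, so that $r\in D(\PPP)^{-1}\Z$. This gives Theorem \ref{thm:few}. Playing off different primes in this way is the device of Minkowski's bound for finite linear groups; cf.\ \cite{Se71} for related results on denominators of Euler characteristics.

For Theorem \ref{thm:main} this argument alone bounds the number of classes only in terms of $K$. Let $e$ be the projector onto a class. We first show, using the archimedean places, that $e$ respects the decomposition $M_\lambda(K)=\bigoplus_xV_\lambda^{\Gamma_x}$. This is a variant of Eichler's theorem on the uniqueness of orthogonal decompositions of definite lattices \cite{Ei52}. We then prove a Weyl law for the rank of $e$ on a single summand, now at all primes, including those dividing $|\Gamma_x|$. It shows that the relative rank is close to a rational number which is integral at every prime, hence to $0$ or $1$. This step is modelled on the proof that the integral group ring of a finite group has no non-trivial idempotents, cf.\ \cite{Sw60}. Finally, Hecke operators link the different summands.

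\subsection*{Organisation of the paper}
Section \ref{sec:notation} contains notation. In Section \ref{sec:hecke} we study the projector onto a class, and in Section \ref{sec:char} we bound characters. The Weyl law modulo $p$ is established in Section \ref{sec:modp} and applied in Section \ref{sec:few} to Theorem \ref{thm:few} and Corollary \ref{cor:two}. Section \ref{sec:sl2} treats the modular group. The local Weyl law at an arbitrary prime occupies Section \ref{sec:local}, and Section \ref{sec:main} completes the proof of Theorem \ref{thm:main}.

\section{Notation}\label{sec:notation}
We fix embeddings $G\subseteq\GL_n$ and $\Qb\subseteq\C$. Implied constants may always depend on $G$, and any further dependence is indicated by subscripts. We write $\chi_\lambda$ for the character and $\omega_\lambda$ for the central character of $V_\lambda$, and put
\[
 d_\lambda=\dim V_\lambda,\qquad \eta_\lambda=d_\lambda/|\lambda| .
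\]
The space $M_\lambda(K)$ vanishes unless $\omega_\lambda$ is trivial on $Z(\Q)\cap K$, and we assume this from now on. We let $\XXX$ be a set of representatives for the finite set $G(\Q)\backslash G(\A_f)/K$.

\subsection{Local groups and coefficients}
For each place $v\mid p$ of $\Qb$ we fix a corresponding embedding $\Qb\subseteq\Qb_p$, and write $\OOO_v\subseteq\Qb$ for the valuation ring. When $v$ is fixed, $E\subseteq\Qb_p$ denotes a sufficiently large finite extension of $\Q_p$, with ring of integers $\OOO$, uniformiser $\varpi$, and residue field $\F$. We then write $V$ for the model of $V_\lambda$ over $E$. No implied constant will depend on $E$. For any prime $p$ we denote by $K_p$ the projection of $K$ to $G(\Q_p)$.

Put $B_p=p^{2n^2}$. A compact subgroup of $G(\Q_p)$ stabilises a lattice in $\Q_p^n$. The full stabiliser $C\subseteq G(\Q_p)$ of such a lattice is compact and open. The elements of $C$ which act trivially on the lattice modulo $p^2$ form a normal torsion-free pro-$p$ subgroup $C_1$ with
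\begin{equation}\label{eq:index}
 [C:C_1]\leq B_p .
\end{equation}
In particular, finite subgroups of $G(\Q_p)$ have order at most $B_p$, and the torsion subgroup of $Z(\Q_p)$ is finite.

\subsection{Cohomology}\label{subsec:cohom}
Let $X$ be the symmetric space of $G(\R)$ and $2q$ its dimension, so that $q=0$ if $G(\R)$ is compact. Put
\[
 H^i(K,V_\lambda)=H^i\big(G(\Q),\operatorname{Maps}(G(\A_f)/K,V_\lambda)\big)=\bigoplus_{x\in\XXX}H^i(\Gamma_x,V_\lambda).
\]
In both of our cases $M_\lambda(K)\subseteq H^q(K,V_\lambda)$ is the image of the cohomology with compact supports. For a $K_p$-module $\sigma$ we let $H^i(K,\sigma)$ be the cohomology of $G(\Q)$ with values in the module of functions $f:G(\A_f)\longrightarrow\sigma$ satisfying $f(xk)=k_p^{-1}f(x)$ for $k\in K$. Thus
\[
 H^i(K,\sigma)=\bigoplus_{x\in\XXX}H^i(x^{-1}\Gamma_xx,\sigma).
\]
The ring $\HHH^{S,p}$ acts on these groups, compatibly with long exact sequences. For $\sigma=V$ the substitution $f(x)\mapsto x_pf(x)$ identifies the two definitions after extension of scalars, and commutes with $\HHH^{S,p}$. If $\Lambda\subseteq V$ is a $K_p$-stable $\OOO$-lattice, then $H^i(K,\Lambda)$ is finitely generated and spans $H^i(K,V)$. Hence all eigenvalues of $\HHH^{S,p}$ are $v$-integral.

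Each $\Gamma_x$ acts properly and cocompactly on the contractible Borel--Serre enlargement of $X$ \cite{BS73}. We fix an invariant triangulation in which the stabiliser of each simplex fixes it pointwise. If $p$ is good, these stabilisers have order prime to $p$. In that case $H^i(K,\sigma)=0$ for $i>2q$ and every $\Z_p$-linear $K_p$-module $\sigma$.

\section{Hecke algebras}\label{sec:hecke}
In this section $G(\R)$ is compact. Then $G(\Q)$ is discrete in $G(\A_f)$ and the groups $\Gamma_x$ are finite.

\subsection{Hecke operators}
Evaluation on $\XXX$ gives $M_\lambda(K)=\bigoplus_{x\in\XXX}V_\lambda^{\Gamma_x}$. Let $P_x$ be the projection onto the summand indexed by $x$. For $g\in G(\A_f)$ the double coset $KgK$ acts by $(T_gf)(y)=\sum_{h\in KgK/K}f(yh)$. Writing $yhK=\gamma xK$ whenever this is possible, we find
\begin{equation}\label{eq:matrix}
 P_yT_gP_x\,\varphi=\sum_{\gamma\in A/\Gamma_x}\gamma\varphi,\qquad A=G(\Q)\cap yKgKx^{-1},
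\end{equation}
for $\varphi\in V_\lambda^{\Gamma_x}$.

Let $\tau:\Qb\longrightarrow\C$ be any embedding. A $G(\R)$-invariant Hermitian product on $V_\lambda\otimes_\tau\C$ yields the Petersson product $\sum_{x}|\Gamma_x|^{-1}\langle f(x),f'(x)\rangle$ on $M_\lambda(K)\otimes_\tau\C$. For this product the $P_x$ are orthogonal projections, and $T_g$ is adjoint to $T_{g^{-1}}$. Since $\HHH^S$ is commutative, it acts by normal operators. Therefore $M_\lambda(K)$ is the direct sum of the eigenspaces of $\HHH^S$, and these are mutually orthogonal for every $\tau$.

\subsection{The projector onto a class}
Let $\CCC\subseteq\EEE_\lambda(K)$ be a class. Let $e\in\End M_\lambda(K)$ be the operator which equals $1$ on the eigenspaces belonging to $\CCC$ and $0$ on the others. As $\HHH^S$ is central in the full Hecke algebra of level $K$, the operator $e$ commutes with every $T_g$, $g\in G(\A_f)$.

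\begin{lemma}\label{lem:integral}
For every place $v\mid p$ the operator $e$ is an $\OOO_v$-linear combination of elements of $\HHH^{S,p}$.
\end{lemma}
\begin{proof}
Let $\theta\in\CCC$ and $\theta'\in\EEE_\lambda(K)\setminus\CCC$. They are not congruent modulo $v$, so that $\theta(T)-\theta'(T)\in\OOO_v^\times$ for some $T\in\HHH^{S,p}$. The element $t_{\theta,\theta'}=(T-\theta'(T))/(\theta(T)-\theta'(T))$ of $\HHH^{S,p}\otimes\OOO_v$ takes the value $1$ at $\theta$ and $0$ at $\theta'$. Hence $e=1-\prod_{\theta\in\CCC}\big(1-\prod_{\theta'\notin\CCC}t_{\theta,\theta'}\big)$.
\end{proof}

Let $\Gamma\subseteq G(\Q)$ be finite and $v\mid p$. For $g\in G(\Q_p)$ we define an endomorphism of $V_\lambda^\Gamma\otimes\Qb_p$ by
\[
 [\Gamma g\Gamma]\,\varphi=\sum_{h\in\Gamma g\Gamma/\Gamma}h\varphi .
\]
We call an endomorphism of $V_\lambda^\Gamma$ \emph{$v$-admissible} if it is a $\overline{\Z}_p$-linear combination of operators $[\Gamma g\Gamma]$, with all the $g$ lying in one compact subgroup of $G(\Q_p)$ which contains $\Gamma$.

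\begin{proposition}\label{prop:diagonal}
We have $e=\bigoplus_{x\in\XXX}e_x$, where $e_x$ is an idempotent endomorphism of $V_\lambda^{\Gamma_x}$ which is $v$-admissible for every finite place $v$.
\end{proposition}
\begin{proof}
Put $e_x=P_xeP_x$. By Lemma \ref{lem:integral} and \eqref{eq:matrix} it is $v$-admissible, the compact subgroup being $x_pK_px_p^{-1}$. In particular it preserves the $\Gamma_x$-invariants of a lattice stable under this subgroup. Since this holds for all $v$, every eigenvalue $a$ of $e_x$ is an algebraic integer.

For every embedding $\tau:\Qb\longrightarrow\C$ both $e$ and $P_x$ become orthogonal projections, so that $\tau(a)\in[0,1]$. All conjugates of the algebraic integer $a(1-a)$ therefore lie in $[0,1/4]$, and $a\in\{0,1\}$. Being self-adjoint, $e_x$ is idempotent. The operator $u=(1-P_x)eP_x$ satisfies $u^*u=e_x-e_x^2=0$. Hence $eP_x=e_x$, and we sum over $x$.
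\end{proof}

\section{Estimates for characters}\label{sec:char}
The decay of normalised characters proved in this section is known, cf.\ \cite[\S1]{CC09}. We include the argument because we need a rate which is valid up to the walls of the Weyl chamber. Let $W$ be the Weyl group of $\Phi$.

\begin{lemma}\label{lem:roots}
Let $\Psi\subsetneq\Phi$ be a root subsystem, possibly empty, and $\Psi^+=\Psi\cap\Phi^+$. For all $w\in W$ we have
\[
 \prod_{\alpha\in\Psi^+}\big|\langle w(\lambda+\rho),\alpha^\vee\rangle\big|\ll\eta_\lambda .
\]
\end{lemma}
\begin{proof}
By Weyl's dimension formula the same product over $\Phi^+$ is a constant multiple of $d_\lambda$, and all its factors are positive integers. It thus suffices to find a root $\alpha\notin\Psi$ whose factor is $\gg|\lambda|$.

Choose $j$ with $\Phi_j\not\subseteq\Psi$. The span of $\Phi_j\setminus\Psi$ is stable under the reflections in the roots of $\Phi_j\setminus\Psi$. It is also stable under the reflections in $\Phi_j\cap\Psi$, because these preserve $\Psi$. As $\Phi_j$ is irreducible, this span contains $\Phi_j$. Hence every coroot of $\Phi_j$ is a linear combination, with bounded coefficients, of coroots $\alpha^\vee$ with $\alpha\in\Phi_j\setminus\Psi$. Since $\max_{\beta\in\Phi_j}\langle w(\lambda+\rho),\beta^\vee\rangle\geq|\lambda|$, the claim follows.
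\end{proof}

\begin{lemma}\label{lem:char}
Let $t\in G(\C)$ be a non-central element of a compact subgroup. Then $\chi_\lambda(t)\ll_t\eta_\lambda$.
\end{lemma}
\begin{proof}
After conjugation $t=\exp(iY_0)$ with $Y_0$ in the real span of the cocharacters of the maximal torus. On this real vector space Weyl's character formula reads
\[
 \chi_\lambda(\exp iY)\prod_{\alpha\in\Phi^+}\big(e^{i\alpha(Y)/2}-e^{-i\alpha(Y)/2}\big)=\sum_{w\in W}\det(w)\,e^{i\langle w(\lambda+\rho),Y\rangle}.
\]
Let $\Psi=\{\alpha\in\Phi\mid\alpha(t)=1\}$, which is a proper subsystem. The lowest term in the Taylor expansion at $Y_0$ of the product on the left is a non-zero multiple of $\prod_{\alpha\in\Psi^+}\alpha(Y-Y_0)$. The differential operator $\prod_{\alpha\in\Psi^+}\partial_{\alpha^\vee}$ maps this polynomial to a positive constant. Indeed, an invariant scalar product identifies $\alpha^\vee$ with a positive multiple of $\alpha$, and $F(\partial)F>0$ for every real homogeneous polynomial $F\neq0$. Applying this operator at $Y_0$ gives
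\[
 \chi_\lambda(t)=c(Y_0)\sum_{w\in W}\det(w)\,e^{i\langle w(\lambda+\rho),Y_0\rangle}\prod_{\alpha\in\Psi^+}\langle w(\lambda+\rho),\alpha^\vee\rangle
\]
with $c(Y_0)$ independent of $\lambda$. Now use Lemma \ref{lem:roots}.
\end{proof}

An element $g\in G(\Qb_p)$ of order at most $N$ is conjugate to one of finitely many $\Qb$-points of the maximal torus. Thus $\chi_\lambda(g)\in\Qb\subseteq\C$, and
\begin{equation}\label{eq:torsion}
 \chi_\lambda(g)\ll_N\eta_\lambda\qquad\text{if $g$ is not central.}
\end{equation}
For a character $\psi$ of a finite group $\Delta$ acting on $V$, let $V^{\Delta,\psi}$ denote the $\psi$-eigenspace. From \eqref{eq:torsion} and the orthogonality relations we get the following.

\begin{cor}\label{cor:invariants}
Let $\Delta\subseteq G(\Q_p)$ be a finite subgroup and $\psi$ a character of $\Delta$ which agrees with $\omega_\lambda$ on $\Delta\cap Z$. Then
\[
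 \dim V^{\Delta,\psi}=\frac{d_\lambda}{[\Delta:\Delta\cap Z]}+O_p(\eta_\lambda).
\]
\end{cor}

\section{Weyl's law modulo $p$}\label{sec:modp}
In this section and the next $G$ is semisimple, and we are in one of the two cases of Theorem \ref{thm:few}.

\subsection{The total dimension}
\begin{lemma}\label{lem:total}
The dimension of $H^i(K,V_\lambda)$ for $i\neq q$ and the codimension of $M_\lambda(K)$ in $H^q(K,V_\lambda)$ are $O_K(\eta_\lambda)$. Moreover, $m(K)>0$ and
\[
 \dim M_\lambda(K)=m(K)d_\lambda+O_K(\eta_\lambda).
\]
\end{lemma}
\begin{proof}
The first assertion is trivial if $G(\R)$ is compact. Otherwise we may replace $\Gamma_x$ by a neat normal subgroup $\Gamma$ of finite index which preserves the orientation of $X$, and take invariants afterwards. For regular $\lambda$ one has $H^i(\Gamma,V_\lambda)=0$ for $i<q$, by the vanishing theorem of Li--Schwermer \cite{LS04} and Saper \cite{Sa05}. By Poincar\'e duality the cohomology with compact supports vanishes for $i>q$. It therefore suffices to bound the cohomology of the Borel--Serre boundary of $\Gamma\backslash X$.

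The dimension of the latter is $O_\Gamma\big(\sum_P\dim H^*(\Gamma\cap P,V_\lambda)\big)$, where $P=LU$ runs over the finitely many $\Gamma$-conjugacy classes of proper rational parabolic subgroups. By the Hochschild--Serre spectral sequence and van Est's theorem,
\[
 \dim H^*(\Gamma\cap P,V_\lambda)\ll_\Gamma\dim H^*(\operatorname{Lie}U,V_\lambda).
\]
By Kostant's theorem \cite{Ko61}, $H^*(\operatorname{Lie}U,V_\lambda)$ is a sum of at most $|W|$ irreducible representations of $L$, with highest weights of the form $w(\lambda+\rho)-\rho$. Each of them has dimension $O(\eta_\lambda)$ by Lemma \ref{lem:roots}, applied to the root system of $L$.

For the second assertion we use the triangulation from Section \ref{subsec:cohom}. Let $s$ run over the $\Gamma_x$-orbits of simplices, with stabilisers $\Gamma_{x,s}$. Each stabiliser meets $Z$ in $Z(\Q)\cap K$, so that Corollary \ref{cor:invariants} gives
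\[
 \sum_i(-1)^i\dim H^i(\Gamma_x,V_\lambda)=\sum_s(-1)^{\dim s}\dim V_\lambda^{\Gamma_{x,s}}
 =|Z(\Q)\cap K|\,\chi(\Gamma_x)\,d_\lambda+O_K(\eta_\lambda).
\]
Finally, $(-1)^q\chi(\Gamma_x)>0$ because $G(\R)$ has discrete series, see \cite{Ha71,Se71}.
\end{proof}

\subsection{Reduction of the coefficients}
Fix a good prime $p$ and a place $v\mid p$. The kernel of the surjection $K_p\longrightarrow G(\F_p)$ is a pro-$p$ group. Hence the irreducible smooth $\Fb_p$-representations of $K_p$ are those of $G(\F_p)$. The finite group $Z(\Q_p)$ has order prime to $p$, lies in $K_p$, and maps isomorphically onto $Z(\F_p)$. Let $\Sigma_\lambda$ be the set of irreducible $\Fb_p$-representations of $G(\F_p)$ on which $Z(\F_p)$ acts by the reduction of $\omega_\lambda$.

Choose a $K_p$-stable lattice $\Lambda\subseteq V$ and put $\overline\Lambda=\Lambda\otimes_\OOO\Fb_p$. All composition factors of $\overline\Lambda$ belong to $\Sigma_\lambda$. For $\GL_2$ asymptotic formulas for their multiplicities were obtained in \cite{Ro14}.

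\begin{lemma}\label{lem:brauer}
There are positive integers $u_\sigma$, independent of $\lambda$, such that for all $\sigma\in\Sigma_\lambda$
\[
 [\overline\Lambda:\sigma]=\frac{u_\sigma}{\nu_p}\,d_\lambda+O_p(\eta_\lambda).
\]
\end{lemma}
\begin{proof}
We use the theory of Brauer characters as in \cite[Part III]{Se77}. An element $g\in G(\F_p)$ of order prime to $p$ lifts to an element $\tilde g\in K_p$ of the same order, and the Brauer character of $\overline\Lambda$ at $g$ is $\chi_\lambda(\tilde g)$. If $g\in Z(\F_p)$, we can take $\tilde g\in Z(\Q_p)$ and obtain the value $\omega_\lambda(\tilde g)d_\lambda$. Otherwise $\tilde g$ is not central, and the value is $O_p(\eta_\lambda)$ by \eqref{eq:torsion}.

Up to $O_p(\eta_\lambda)$ this is $d_\lambda/[G(\F_p):Z(\F_p)]$ times the Brauer character of $\Ind_{Z(\F_p)}^{G(\F_p)}\omega_\lambda$. The multiplicities of composition factors are fixed linear functions of the Brauer character. The multiplicity of $\sigma\in\Sigma_\lambda$ in the induced representation equals its multiplicity in the regular representation, which is the dimension of the projective cover of $\sigma$. This dimension is a positive multiple of the order of a Sylow $p$-subgroup of $G(\F_p)$, and we let $u_\sigma$ be the quotient.
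\end{proof}

\subsection{Prescribed eigenvalues}
For $\CCC\subseteq\EEE_\lambda(K)$ let $M_\lambda(K)_\CCC$ be the sum of the corresponding generalised eigenspaces.

\begin{proposition}\label{prop:modp}
To every subset $\CCC\subseteq\EEE_\lambda(K)$ which is closed under congruence modulo $v$ one can attach a number $r_p(\CCC)\in\nu_p^{-1}\Z$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item $\dim M_\lambda(K)_\CCC=r_p(\CCC)d_\lambda+O_{K,p}(\eta_\lambda)$, uniformly in $\CCC$.
\item $r_p$ is additive on disjoint unions.
\item If $G(\R)$ is compact and $\CCC\neq\emptyset$, then $r_p(\CCC)>0$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\SSS$ be the set of homomorphisms $\HHH^{S,p}\longrightarrow\Fb_p$ obtained by reducing the elements of $\CCC$. A subscript $\SSS$ will denote the sum of the generalised eigenspaces whose systems of eigenvalues lie in $\SSS$, or reduce into $\SSS$. By the assumption on $\CCC$ we have $M_\lambda(K)_\CCC=M_\lambda(K)_\SSS$. For $\sigma=V$, and for finite-dimensional smooth $\Fb_p$-representations $\sigma$ of $K_p$, put
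\[
 \chi_\SSS(\sigma)=\sum_i(-1)^{i-q}\dim H^i(K,\sigma)_\SSS\in\Z .
\]
This sum is finite because $p$ is good, and it is additive in short exact sequences. For irreducible $\sigma$ over $\Fb_p$ it is $O_{K,p}(1)$, uniformly in $\SSS$.

If $E$ is large enough, the long exact sequence attached to $0\to\Lambda\xrightarrow{\varpi}\Lambda\to\Lambda/\varpi\to0$ is the direct sum of its localisations at maximal ideals of $\HHH^{S,p}\otimes\OOO$ with residue field $\F$. A finitely generated $\OOO$-module $N$ has rank $\dim_\F N/\varpi N-\dim_\F N[\varpi]$. It follows that
\begin{equation}\label{eq:euler}
 \chi_\SSS(V)=\chi_\SSS(\overline\Lambda)=\sum_{\sigma\in\Sigma_\lambda}[\overline\Lambda:\sigma]\,\chi_\SSS(\sigma).
\end{equation}
We define
\[
 r_p(\CCC)=\nu_p^{-1}\sum_{\sigma\in\Sigma_\lambda}u_\sigma\chi_\SSS(\sigma).
\]
By Lemma \ref{lem:total} we have $\dim M_\lambda(K)_\CCC=\chi_\SSS(V)+O_K(\eta_\lambda)$. Hence (i) follows from \eqref{eq:euler} and Lemma \ref{lem:brauer}. Disjoint closed sets $\CCC$ have disjoint reductions $\SSS$, which gives (ii).

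If $G(\R)$ is compact, there is cohomology only in degree $0$, and $\chi_\SSS(\sigma)\geq0$ for all $\sigma$. For $\CCC\neq\emptyset$ the left hand side of \eqref{eq:euler} is positive. Thus $\chi_\SSS(\sigma)>0$ for some $\sigma\in\Sigma_\lambda$, and (iii) follows.
\end{proof}

\section{Congruences modulo few primes}\label{sec:few}
\begin{proof}[Proof of Theorem \ref{thm:few}]
Choose one place above each $p\in\PPP$. Let $\CCC$ be a union of $\PPP$-classes. Proposition \ref{prop:modp} applies to $\CCC$ at every $p\in\PPP$, and shows that the numbers $r_p(\CCC)$ differ by $O_{K,\PPP}(|\lambda|^{-1})$. Since they lie in the discrete sets $\nu_p^{-1}\Z$, they coincide when $|\lambda|$ is large. Their common value $r(\CCC)$ satisfies
\begin{equation}\label{eq:r}
 r(\CCC)\in D(\PPP)^{-1}\Z,\qquad \dim M_\lambda(K)_\CCC=r(\CCC)d_\lambda+O_{K,\PPP}(\eta_\lambda).
\end{equation}
By discreteness again we have $r(\CCC)\geq0$ for large $|\lambda|$, and $r(\EEE_\lambda(K))=m(K)$ by Lemma \ref{lem:total}. The required size of $|\lambda|$ does not depend on $\CCC$.

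As $r$ is additive, at most $D(\PPP)m(K)$ of the $\PPP$-classes have $r>0$. If $G(\R)$ is compact there are no others, by Proposition \ref{prop:modp}(iii). In general let $\CCC_0$ be the union of the others. Then $r(\CCC_0)=0$, so that
\[
 \dim M_\lambda(K)_{\CCC_0}\ll_{K,\PPP}\eta_\lambda\ll_K|\lambda|^{-1}\dim M_\lambda(K)
\]
by \eqref{eq:r} and Lemma \ref{lem:total}.
\end{proof}

For odd $d\geq1$ put $w_d=2$, and for even $d$ put
\[
 w_d=2\prod_{\ell:\ (\ell-1)\mid d}\ell^{1+\operatorname{ord}_\ell(d)},
\]
the product being over primes. Thus $w_2,w_4,w_6,w_8,w_{10}$ equal $24,240,504,480,264$. For these five values of $d$ one has
\begin{equation}\label{eq:zeta}
 \tfrac12|\zeta(1-d)|=w_d^{-1}.
\end{equation}

\begin{lemma}\label{lem:minkowski}
For every integer $N\geq1$ there are infinitely many primes $p'$ such that for all $d_1,\ldots,d_r\geq1$ the greatest common divisor of $N$ and $\prod_i(p'^{\,d_i}-1)$ divides $\prod_iw_{d_i}$.
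\end{lemma}
\begin{proof}
By Dirichlet's theorem there are infinitely many primes $p'\equiv3\bmod8$ which are primitive roots modulo $\ell^2$ for all odd primes $\ell\mid N$. For these, $\operatorname{ord}_\ell(p'^{\,d}-1)=\operatorname{ord}_\ell(w_d)$ for all $d$ and all $\ell\mid2N$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:two}]
Choose a good prime $p'$ by Lemma \ref{lem:minkowski} with $N=|G(\F_p)|$. The group $K_{p'}$ is conjugate to a subgroup of $\GL_n(\Z_{p'})$, so that $\nu_{p'}$ divides $\prod_{d\leq n}(p'^{\,d}-1)$. Hence $D(\PPP)$ divides $\prod_{d\leq n}w_d$, which proves (i).

In (ii) the degrees $d_i$ of the Weyl group are $(2,6)$, $(2,4,6)$, $(2,4,4,6)$, and $(2,4,6,8)$. Put $z=|Z(\Qb)|$. All points of $Z$ are rational and lie in $K$. Therefore $z\nu_p=\prod_i(p^{d_i}-1)$, and similarly for $p'$, so that $zD(\PPP)\leq\prod_iw_{d_i}$. The mass formula for simply connected groups which are compact over $\R$ and split at all primes states that
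\[
 \sum_{x\in\XXX}|\Gamma_x|^{-1}=\prod_i\tfrac12|\zeta(1-d_i)|,
\]
see \cite[\S5]{Gr96}. By \eqref{eq:zeta} this gives $m(K)=z\prod_iw_{d_i}^{-1}$. Hence $D(\PPP)m(K)\leq1$, and we conclude by Theorem \ref{thm:few}(i).
\end{proof}

The bound for $\Sp_{2g}$ mentioned in the introduction follows in the same way from Harder's formula $\chi(\Sp_{2g}(\Z))=\prod_{i=1}^g\zeta(1-2i)$.

\section{The modular group}\label{sec:sl2}
Here we replace Proposition \ref{prop:modp} by an explicit version, which rests on the weight filtration as in \cite{Jo82}.

\subsection{Modular forms modulo $p$}
Let $p\geq5$, and let $\overline M_j$ be the space of modular forms of level one and even weight $j$ over $\Fb_p$. Then $\bigoplus_j\overline M_j=\Fb_p[E_4,E_6]$. Let $A$ and $B$ be the reductions of the Eisenstein series $E_{p-1}$ and $E_{p+1}$ with constant term $1$. We use the following facts.
\begin{enumerate}[label=(\alph*)]
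\item The Fourier expansion of $A$ is $1$, and $A$ and $B$ are coprime in $\Fb_p[E_4,E_6]$, see \cite{Se73}. In particular, multiplication by $A$ commutes with $T_\ell$ for $\ell\neq p$.
\item For $f\in\overline M_j$ and $\ell\neq p$ one has $T_\ell(Bf)\equiv\ell BT_\ell f$ modulo $A$, see \cite{Ro80} and \cite[\S7]{Ed92}.
\end{enumerate}
Put $W_j=\overline M_j/A\overline M_{j-p+1}$. Let $L$ be either $(p^2-1)/2$ or $p^2-1$, and put $b=L/12$. Then $b$ is an integer and $p-1$ divides $L$. By (a) and (b), multiplication by $B^{L/(p+1)}$ is an injection
\begin{equation}\label{eq:B}
 W_j\longrightarrow W_{j+L}\qquad(j\geq0).
\end{equation}
It multiplies the eigenvalues of $T_\ell$ by $\big(\frac\ell p\big)$ if $L=(p^2-1)/2$, and preserves them if $L=p^2-1$. Since $\dim\overline M_{j+L}=\dim\overline M_j+b$ for $j\geq0$, the map \eqref{eq:B} is bijective for $j\geq p-1$.

\begin{lemma}\label{lem:sl2}
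Let $v\mid p$, and let $\CCC$ be a set of normalised eigenforms in $S_k(\SL_2(\Z))$ which is neither empty nor the set of all such forms. Suppose that $\CCC$ is closed under congruence modulo $v$. If $L=(p^2-1)/2$, suppose that it is even closed under congruence up to twist. Then there is an integer $a$ with $0<a<b$ such that
\[
 \Big||\CCC|-\frac ab\cdot\frac k{12}\Big|\leq b+1 .
\]
\end{lemma}
\begin{proof}
Let $\SSS$ be the set of reductions of the systems $(a_\ell(f))_{\ell\neq p}$ for $f\in\CCC$, together with their quadratic twists if $L=(p^2-1)/2$. Put $\mu_j=\dim(W_j)_\SSS$. By \eqref{eq:B} we have $\mu_j\leq\mu_{j+L}$, with equality for $j\geq p-1$. Write $k=k_0+hL$ with $2\leq k_0\leq L$ and $h\geq0$, and let
\[
 a=\sum_{i=1}^{L/(p-1)}\mu_{k_0+i(p-1)} .
\]
The space $\overline M_k$ has a Hecke stable filtration whose graded pieces are the $W_j$ with $0\leq j\leq k$ and $j\equiv k\bmod(p-1)$. Hence
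\[
 \dim(\overline M_k)_\SSS=\dim(\overline M_{k_0})_\SSS+ha,\qquad 0\leq\dim(\overline M_{k_0})_\SSS\leq b+1,\qquad 0\leq a\leq b .
\]
The left hand side of the first equation counts the eigenforms of weight $k$ in characteristic $0$ which reduce into $\SSS$. These are the elements of $\CCC$ and possibly the Eisenstein series. Thus $|\CCC|\in[ha-1,ha+b+1]$, whereas $ak/L\in[ha,ha+b]$. This proves the inequality.

If $a=0$, then $\mu_j=0$ for all $j>k_0$ in the residue class of $k$. Since $\mu_j\leq\mu_{j+L}$, the same holds for all $j$ in this class, which contradicts $\CCC\neq\emptyset$. The complement of $\CCC$ gives a set $\SSS'$ disjoint from $\SSS$ and an integer $a'>0$. We have $a+a'\leq b$, so that $a<b$.
\end{proof}

\subsection{Comparison of primes}
\begin{proof}[Proof of Theorem \ref{thm:sl2}]
Put $b_p=(p^2-1)/24$ in (i) and $b_p=(p^2-1)/12$ in (ii). Suppose that the equivalence relation in question has more than one class, and let $\CCC$ be a non-empty union of classes which does not contain all forms. For every $p\in\PPP$, Lemma \ref{lem:sl2} gives an integer $0<a_p<b_p$ with
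\[
 \Big|\frac{12|\CCC|}k-\frac{a_p}{b_p}\Big|\leq\frac{24b_p}k .
\]
For $p,p'\in\PPP$ we have $24(b_p+b_{p'})b_pb_{p'}<(\max\PPP)^6/36<k$. Hence $a_p/b_p$ and $a_{p'}/b_{p'}$ differ by less than $1/(b_pb_{p'})$, and are therefore equal. The common value lies strictly between $0$ and $1$, and its denominator divides $\gcd_pb_p$.

In (i) this greatest common divisor is $1$, which is a contradiction. In (ii) it is $2$. The common value is then $1/2$, and $\big||\CCC|-k/24\big|\leq b_p+1$ for all $p\in\PPP$. If there were three or more classes, this would apply to two of them and to their union. That gives $k/24\leq3(b_p+1)$, contrary to $k\geq p^6$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sl2}]
The first assertion is Lemma \ref{lem:minkowski} with $N=p^2-1$ and the single degree $2$.

For the second put $Y=k^{1/6}$, and suppose that the greatest common divisor exceeds $24$. Then all primes in $(Y/2,Y]$ are congruent to $\pm1$ modulo some $N$, where $N$ is $9$, $16$, or a prime $\geq5$. The number of primes in this interval is asymptotic to $Y/(2\log Y)$. For $N<29$ and large $Y$ this contradicts the prime number theorem for arithmetic progressions, because $\varphi(N)>2$. For $29\leq N\leq\sqrt Y$ the two residue classes contain at most $8Y/(28\log Y)$ primes up to $Y$, by the Brun--Titchmarsh inequality. For $N>\sqrt Y$ they contain at most $2\sqrt Y+2$ integers up to $Y$. So these cases are impossible for large $Y$ as well.
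\end{proof}

\section{Weyl's law for $p$-adic idempotents}\label{sec:local}
We return to reductive groups $G$. In this section $p$ is an arbitrary prime and $v\mid p$. Our aim is the following result.

\begin{proposition}\label{prop:local}
Let $\Gamma\subseteq G(\Q)$ be a finite subgroup such that $\omega_\lambda$ is trivial on $\Gamma\cap Z$. Let $\eps$ be a $v$-admissible idempotent endomorphism of $V_\lambda^\Gamma$. Then there is a rational number $\delta\in[0,1]$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item The denominator of $\delta$ is at most $B_p$ and is prime to $p$.
\item $\rk\eps=\delta\,[\Gamma:\Gamma\cap Z]^{-1}d_\lambda+O_p(\eta_\lambda)$.
\item If $\delta=0$, then $\eps=0$. If $\delta=1$, then $\eps=1$.
\end{enumerate}
\end{proposition}

If $p$ divides $|\Gamma|$, taking $\Gamma$-invariants does not commute with reduction modulo $p$, and the method of Section \ref{sec:modp} does not apply. We work with modules over the completed group ring instead.

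\subsection{Monomial modules}
Let $H\subseteq G(\Q_p)$ be a compact open subgroup. We assume that $\OOO$ contains all roots of unity of order at most $B_p$. The ring $\OOO[[H]]$ is noetherian \cite{La65}, and it is local if $H$ is a pro-$p$ group.

The endomorphism ring of a finitely generated $\OOO[[H]]$-module is profinite. For each of its elements $a$ the sequence $a^{m!}$ converges to an idempotent. If the module is indecomposable, this limit is $0$ or $1$, so that $1-a$ or $a$ is a unit, and the endomorphism ring is local. Hence the Krull--Schmidt theorem holds for finitely generated $\OOO[[H]]$-modules.

For a finite subgroup $\Delta\subseteq H$ and a character $\psi:\Delta\longrightarrow\OOO^\times$ put
\[
 I_H(\Delta,\psi)=\OOO[[H]]\otimes_{\OOO[\Delta]}\psi,\qquad\text{so that}\qquad \Hom_H\big(I_H(\Delta,\psi),V\big)=V^{\Delta,\psi}.
\]
The next two lemmas are profinite versions of standard facts on linear source modules of finite groups, cf.\ \cite{Bo98}.

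\begin{lemma}\label{lem:pro-p}
Suppose that $H$ is a pro-$p$ group. Then every module $I_H(R,\phi)$ is indecomposable. If $I_H(R,\phi)\simeq I_H(R',\phi')$ and $|R|=|R'|$, the pairs $(R,\phi)$ and $(R',\phi')$ are conjugate in $H$.
\end{lemma}
\begin{proof}
A cyclic module over a local ring is indecomposable. An isomorphism as in the lemma gives a generator $u$ of $I_H(R',\phi')$ on which $R$ acts by $\phi$.

Let $U\subseteq H$ be an open normal subgroup with $U\cap R'=1$, and extend $\phi'$ to $UR'$ trivially on $U$. The $U$-coinvariants of $I_H(R',\phi')$ are a direct sum of lines indexed by $H/UR'$. Since $\phi$ and $\phi'$ are trivial modulo $\varpi$, the image of $u$ in the permutation module $\F[H/UR']$ is $R$-invariant. The sum of its coordinates is non-zero, because it is a generator. An $R$-orbit of length greater than one contributes zero to this sum. Hence $u$ has a non-zero coordinate at some coset $hUR'$ which is fixed by $R$, and $R$ must act on the corresponding line by $\phi$. In other words,
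\[
 h^{-1}Rh\subseteq UR'\qquad\text{and}\qquad\phi(r)=\phi'(h^{-1}rh)\quad\text{for all }r\in R .
\]
The sets of $h\in H$ with these properties are closed, non-empty, and decrease with $U$. By compactness they have a common element, and this element conjugates the two pairs.
\end{proof}

\begin{lemma}\label{lem:monomial}
Suppose that $H$ has a normal Sylow pro-$p$ subgroup $H_p$ with abelian quotient. Then $I_H(\Delta,\psi)$ is a direct sum of indecomposable modules of the form $I_H(\Delta',\psi')$, where $\Delta'$ contains $\Delta$ with index prime to $p$ and $\psi'$ extends $\psi$.
\end{lemma}
\begin{proof}
Let $R=\Delta\cap H_p$ and $\phi=\psi|_R$. Let $N\supseteq\Delta$ be the stabiliser in $H$ of the pair $(R,\phi)$. By the Schur--Zassenhaus theorem $N=(N\cap H_p)\rtimes J$ for a finite abelian group $J$ of order prime to $p$, and we can choose $J$ so that it contains a complement of $R$ in $\Delta$. Put $\Delta'=RJ\supseteq\Delta$. The character $\phi$ extends to $\Delta'$ trivially on $J$. As $\Delta'/R$ is abelian of order prime to $p$, it follows that $\Ind_\Delta^{\Delta'}\psi$ is a direct sum of characters $\psi'$ extending $\psi$. It remains to show that $I=I_H(\Delta',\psi')$ is indecomposable.

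We have
\[
 I|_{H_p}=\bigoplus_{h\in H/H_p\Delta'}I_{H_p}\big(hRh^{-1},\phi(h^{-1}\cdot h)\big).
\]
Since $H_p\Delta'=H_pN$, Lemma \ref{lem:pro-p} shows that the summands are indecomposable and pairwise non-isomorphic. Conjugation by $H$ permutes their isomorphism classes transitively. The restriction to $H_p$ of a non-zero direct summand of $I$ has one of them as a direct summand, and therefore all of them. By the Krull--Schmidt theorem its complement in $I$ is zero.
\end{proof}

\subsection{Proof of Proposition \ref{prop:local}}
Let $Z_0$ be the torsion subgroup of $Z(\Q_p)$. We enlarge the compact group in the definition of admissibility to a lattice stabiliser $C$ which contains $Z_0$, and take $C_1\subseteq C$ as in \eqref{eq:index}. Let $\Delta=\Gamma Z_0$, and let $\psi$ be the character of $\Delta$ which is trivial on $\Gamma$ and equals $\omega_\lambda$ on $Z_0$. Put $I=I_C(\Delta,\psi)$. Then $\Hom_C(I,V)=V^\Gamma$.

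\subsubsection*{Definition of $\delta$}
For $g\in C$ the group $\Delta$ acts by $\psi$ on the element $\sum_{h\in\Gamma g\Gamma/\Gamma}h\otimes1$ of $I$. This element therefore defines an endomorphism of $I$, which induces $[\Gamma g\Gamma]$ on $V^\Gamma$. Hence $\eps$ is induced by some $a\in\End_C(I)$. By continuity it is also induced by the idempotent $\tilde\eps=\lim_ma^{m!}$. The direct summand $Q=\tilde\eps I$ of $I$ satisfies
\[
 \rk\eps=\dim\Hom_C(Q,V).
\]
Over the local ring $\OOO[[C_1]]$ the module $I$ is free of rank $[C:C_1]/|\Delta|$. Thus $Q$ is free of some rank $r$, and we define
\[
 \delta=\frac{r\,|\Delta|}{[C:C_1]}\in[0,1].
\]
The denominator of $\delta$ is at most $B_p$. If $\delta=0$ then $Q=0$, and if $\delta=1$ then $Q=I$. This proves (iii).

\subsubsection*{Restriction to subgroups}
Let $H$ be a subgroup with $C_1Z_0\subseteq H\subseteq C$ which satisfies the hypothesis of Lemma \ref{lem:monomial}. By Mackey's formula $I|_H$ is a direct sum of modules induced from characters of groups $H\cap g\Delta g^{-1}$ with $g\in C$. Lemma \ref{lem:monomial} and the Krull--Schmidt theorem give
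\begin{equation}\label{eq:restriction}
 Q|_H\simeq\bigoplus_iI_H(\Delta_i,\psi_i),\qquad r=\sum_i\frac{[H:C_1]}{|\Delta_i|}.
\end{equation}
Here $\Delta_i\cap Z=Z_0$, the character $\psi_i$ equals $\omega_\lambda$ on $Z_0$, and the $p$-part of $|\Delta_i|$ divides $|\Delta|$. The number of summands is at most $r\leq B_p$.

\subsubsection*{Proof of (i)}
Let $H$ be the product of $Z_0$ with a Sylow pro-$p$ subgroup of $C$. Then \eqref{eq:restriction} gives
\[
 \delta=\frac1{[C:H]}\sum_i\frac{|\Delta|}{|\Delta_i|}.
\]
Since $[C:H]$ is prime to $p$, this number is $p$-integral.

\subsubsection*{Proof of (ii)}
Let $\overline C=C/C_1Z_0$, and let $H$ be the inverse image of a cyclic subgroup $\overline H\subseteq\overline C$. As $Z_0$ is central, $H/C_1$ is abelian, so that \eqref{eq:restriction} applies. We have $[H:C_1]=|\overline H||Z_0|$, and Corollary \ref{cor:invariants} yields
\begin{equation}\label{eq:cyclic}
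 \dim\Hom_H(Q,V)=\sum_i\dim V^{\Delta_i,\psi_i}=\frac{r}{|\overline H|}\,d_\lambda+O_p(\eta_\lambda).
\end{equation}
The space $\Hom_{C_1}(Q,V)$ is a finite-dimensional representation of $\overline C$ over $E$. Its $\overline H$-invariants are $\Hom_H(Q,V)$, and its $\overline C$-invariants are $\Hom_C(Q,V)$.

By Artin's induction theorem the trivial character of $\overline C$ equals $\sum_{\overline H}a_{\overline H}\Ind_{\overline H}^{\overline C}1$. Here $\overline H$ runs over the cyclic subgroups, and the rational numbers $a_{\overline H}$ can be bounded in terms of $|\overline C|\leq B_p$. Evaluation at the identity shows that $\sum a_{\overline H}/|\overline H|=1/|\overline C|$. By Frobenius reciprocity and \eqref{eq:cyclic},
\[
 \rk\eps=\sum_{\overline H}a_{\overline H}\dim\Hom_H(Q,V)=\frac{r}{|\overline C|}\,d_\lambda+O_p(\eta_\lambda).
\]
Finally, $r/|\overline C|=\delta|Z_0|/|\Delta|=\delta\,[\Gamma:\Gamma\cap Z]^{-1}$. \qed

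\begin{cor}\label{cor:idempotent}
There is a constant $c_0$ depending only on $G$ with the following property. Let $|\lambda|\geq c_0$, let $\Gamma\subseteq G(\Q)$ be finite, and let $\eps$ be an idempotent endomorphism of $V_\lambda^\Gamma$ which is $v$-admissible for every finite place $v$. Then $\eps=0$ or $\eps=1$.
\end{cor}
\begin{proof}
We may assume that $V_\lambda^\Gamma\neq0$, so that $\omega_\lambda$ is trivial on $\Gamma\cap Z$. For each prime $p\leq B_2$ choose a place above $p$, and let $\delta_p$ be the number given by Proposition \ref{prop:local}. Since $|\Gamma|\leq B_2$, these numbers differ by $O(|\lambda|^{-1})$. Their denominators are bounded, so that they coincide if $c_0$ is large enough. The denominator of their common value is at most $B_2$, and it has no prime factor $p\leq B_2$. The common value is therefore $0$ or $1$, and we apply Proposition \ref{prop:local}(iii).
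\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}
Let $G(\R)$ be compact. It remains to link the summands of $M_\lambda(K)$ by Hecke operators.

\begin{lemma}\label{lem:link}
Suppose that $G$ satisfies weak approximation. There is a constant $c_1$ depending on $K$ such that for $|\lambda|\geq c_1$ and all $x,y\in\XXX$ there exists $g\in G(\A_f)$ with $P_yT_gP_x\neq0$. If $\omega_\lambda$ is trivial on the torsion subgroup of $Z(\Q)$, the same constant works for all open subgroups $K'\subseteq K$.
\end{lemma}
\begin{proof}
Let $K'=K$ in the first case. Let $S_0$ be the smallest possible choice of $S$ for $K$. By weak approximation we can choose the representatives in $\XXX$ with trivial components at $S_0$. For $K'\subsetneq K$ we choose the representatives in the compact set $\Omega=\XXX K$.

Given representatives $x$ and $y$, take $g=y^{-1}x$. The set in \eqref{eq:matrix} is then
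\[
 A=G(\Q)\cap(yK'y^{-1})(xK'x^{-1}).
\]
It contains $1$, and it lies in the finite set $G(\Q)\cap(\Omega K\Omega^{-1})^2$, which does not depend on $K'$.

We claim that $\omega_\lambda(z)=1$ for all $z\in A\cap Z(\Q)$. Write $z=k_1k_2$ with $k_1\in yK'y^{-1}$ and $k_2\in xK'x^{-1}$. As $z$ is central, $k_1$ and $k_2$ commute, so that $z$ generates a relatively compact subgroup of $G(\A_f)$. Hence $z$ has finite order, which proves the claim in the second case. In the first case the component of $z$ at $S_0$ lies in $K_{S_0}$ by the choice of $x$ and $y$. For $\ell\notin S_0$ the central torsion element $z$ lies in $K_\ell$, because $K_\ell$ is a maximal compact subgroup. Thus $z\in Z(\Q)\cap K$, and the claim holds by our standing assumption on $\omega_\lambda$.

Lemma \ref{lem:char} now gives
\[
 \tr\Big(\sum_{\gamma\in A}\gamma\ \Big|\ V_\lambda\Big)=|A\cap Z(\Q)|\,d_\lambda+O_K(\eta_\lambda),
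\]
which is non-zero for large $|\lambda|$. By \eqref{eq:matrix} the operator $\sum_{\gamma\in A}\gamma$ is the composition of $\sum_{\gamma\in\Gamma_x}\gamma:V_\lambda\longrightarrow V_\lambda^{\Gamma_x}$ with $P_yT_gP_x$. Hence $P_yT_gP_x\neq0$.
\end{proof}

Let $|\lambda|\geq c=\max\{c_0,c_1\}$. We work at level $K$, or at level $K'\subseteq K$ in the second part of the theorem. Let $\CCC$ be a class and $e$ the projector onto it. By Proposition \ref{prop:diagonal} and Corollary \ref{cor:idempotent} we have $e=\sum_x\eps_xP_x$ with $\eps_x\in\{0,1\}$. Since $e$ commutes with all Hecke operators,
\[
 (\eps_y-\eps_x)P_yT_gP_x=P_y(eT_g-T_ge)P_x=0
\]
for all $x$, $y$, and $g$. By Lemma \ref{lem:link} all the $\eps_x$ are equal. As $\CCC$ is non-empty, $e=1$. Hence $\CCC$ contains every system of eigenvalues, and Theorem \ref{thm:main} is proved. \qed

\end{document}
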